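# Monodromy of rank two holomorphic connections: the problems of Ghys and of Bers–Katz

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which representations of a closed surface group into $\mathrm{SL}_2(\mathbb C)$ are monodromies of holomorphic connections on the trivial bundle. The irreducible ones are exactly the non-elementary representations. It follows that every compact quotient of $\mathrm{SL}_2(\mathbb C)$ contains holomorphic curves of every genus $g\ge2$. We also determine, on every compact Riemann surface of genus at least two, which $\mathrm{SL}_2(\mathbb C)$-bundles carry a holomorphic connection with Fuchsian monodromy.

## 1. Introduction

Let $\Sigma$ be a closed oriented surface of genus $g\ge2$. Put $n=3g-3$ and $G=\mathrm{SL}_2(\mathbb C)$. A *bundle* is a holomorphic rank two vector bundle with trivialized determinant, and all connections respect this trivialization. A *system* $(X,A)$ is a marked Riemann surface $X$ with a traceless $2\times 2$ matrix $A$ of holomorphic 1-forms. Its monodromy is that of $d+A$.

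A representation $\pi_1\Sigma\to G$ is *elementary* if it preserves a point of $\mathbb H^3$, a point of $\mathbb{CP}^1$, or a pair of points of $\mathbb{CP}^1$. It is *Fuchsian* if it is conjugate to a discrete faithful representation into $\mathrm{SL}_2(\mathbb R)$.

We solve two problems.

* **Ghys** (see [Gh], [CDHL]). Which representations are monodromies of systems? The motivation is that a system with monodromy in a lattice $\Gamma$ gives a holomorphic map $X\to G/\Gamma$.
* **Bers–Katz** ([Ka, pp. 555–556], as formulated in the introduction of [BDHH1]). Given $X$, which bundles on $X$ carry a holomorphic connection with Fuchsian monodromy?

### Previous results

The Riemann–Hilbert map, from conjugacy classes of irreducible systems to the character variety, is a local biholomorphism everywhere in genus two [CDHL] and generically in every genus [BD]. Let $\mathrm{QD}(X)$ be the space of holomorphic quadratic differentials. Call $(X,A)$ *regular* if the map $B\mapsto\operatorname{tr}(AB)$, from traceless matrices of holomorphic 1-forms to $\mathrm{QD}(X)$, is onto. Marković and Tošić [MT] proved that the Riemann–Hilbert map is a local biholomorphism exactly at the regular systems.

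Biswas, Dumitrescu, Heller and Heller [BDHH2] found a compact quotient $G/\Gamma$ containing a curve of genus two. The strongest result on Ghys' problem is due to Lin and Marković [LM]. They proved that every *discrete faithful* representation is the monodromy of a system, on a set of surfaces that is dense in the moduli space $\mathcal M_g$. They deduced that every compact quotient contains curves of sufficiently large genus.

For the Bers–Katz problem, the classical example is the uniformizing bundle. In [BDHH1], Fuchsian connections were constructed on one special hyperelliptic surface in each genus, on the trivial bundle and on certain symmetric very stable bundles.

### New results

**Theorem A.** *A representation $\rho:\pi_1\Sigma\to G$ is the monodromy of a system if and only if one of the following holds.*

1. *$\rho$ is non-elementary.*
2. *$\rho$ is reducible and its image contains a loxodromic element.*
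3. *$\rho$ is conjugate to $\begin{pmatrix}1&p\\0&1\end{pmatrix}$, where $p\in H^1(\Sigma,\mathbb C)$ is zero or satisfies Haupt's conditions.*

*In case 1, the surfaces carrying a regular system with monodromy $\rho$ project to a dense subset of $\mathcal M_g$.*

To state Haupt's conditions, put $\operatorname{vol}(p)=\sum\operatorname{Im}(\overline{p(a_i)}p(b_i))$ for a symplectic basis $a_i,b_i$. The conditions are that $\operatorname{vol}(p)>0$ and that, if the image of $p$ is a lattice in $\mathbb C$, then $\operatorname{vol}(p)$ is at least twice its covolume. They characterize the periods of nonzero abelian differentials [Ha], [Kap].

Theorem A is the analogue for systems of the Gallo–Kapovich–Marden theorem on projective structures [GKM] and of the density theorem of Baba–Gupta [BG].

**Corollary B.** *Let $\Gamma<G$ be a discrete subgroup.*

1. *If $\Gamma$ is cocompact and torsion-free, every continuous map $\Sigma\to G/\Gamma$ is homotopic to a map that is holomorphic for some complex structure on $\Sigma$.*
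2. *If $\Gamma$ is non-elementary (for example, any lattice), then for every $g\ge2$ a dense set of $X\in\mathcal M_g$ admits a generically injective holomorphic immersion into $G/\Gamma$.*

**Theorem C.** *Let $E$ be a bundle on a compact Riemann surface $X$ of genus $g\ge2$. The following are equivalent.*

1. *$E$ has a holomorphic connection with Fuchsian monodromy.*
2. *$E$ has infinitely many such connections, with pairwise non-conjugate monodromies.*
3. *$E$ has an irreducible holomorphic connection.*
4. *$E$ is not of the form $L\oplus L^{-1}$ with $\deg L\neq0$, and, if $g=2$, it is not a non-split extension of $L^{-1}$ by $L$ with $\deg L=0$ and $L^2\not\cong\mathcal O$.*

In particular, every compact Riemann surface of genus at least two carries infinitely many systems with Fuchsian monodromy.

### Method

We study connections of size $N\to\infty$ whose leading term has as determinant a Jenkins–Strebel differential with $n$ cylinders. The traces around the cylinders oscillate, so a bounded correction prescribes them exactly. Only the complex Fenchel–Nielsen twists then remain, and rough estimates show that they sweep out a large set.

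Theorem C needs a further input of independent interest. The connections on any bundle satisfying (3) degenerate to Higgs bundles whose determinants fill an open set (Proposition 6.3).

The link between Strebel differentials and Fenchel–Nielsen coordinates appears in [HN]. WKB estimates were applied to these problems in [BDHH1], with Mochizuki's appendix, and in [LM]. The idea of moving a representation towards infinity by mapping classes is also central in [LM]. We use no theorem from these three papers.

## 2. Twist parameters

Let $\mathcal P=\{c_1,\dots,c_n\}$ be a pants decomposition, with pants $P_v$ and base points $p_v\in P_v$. For each $j$ choose an arc $\delta_j$ between base points that crosses $c_j$ once and meets no other cuff.

By van Kampen's theorem, a flat $G$-bundle with frames at the $p_v$ is determined by its *data* $(\rho_v,D_j)$. Here $\rho_v:\pi_1(P_v,p_v)\to G$ is the monodromy and $D_j$ is the transport along $\delta_j$. Let $M_j$ be the monodromy around $c_j$, based at the initial point of $\delta_j$ by means of $\delta_j$. The only relations say that $D_j$ conjugates $M_j$ to the corresponding monodromy at the end point of $\delta_j$.

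Suppose each $M_j$ is loxodromic. Write $M_j=\exp(\xi_jH_j)$, where $H_j$ has eigenvalues $\pm1$ and $\operatorname{Re}\xi_j\ne0$. The centralizer of $M_j$ is $\exp(\mathbb CH_j)$. For $\tau\in\mathbb C^n$ let $\rho^\tau$ be the representation with data
$$(\rho_v,\ D_j\exp(\tau_jH_j)).$$
Adding $2\pi i$ to $\tau_j$ changes nothing, and adding $\xi_j$ performs a Dehn twist about $c_j$. Writing $\mathrm{Mod}$ for the mapping class group, we get
$$\rho^\tau\in\mathrm{Mod}\cdot\rho\quad\text{for all }\tau\in\Lambda:=\bigoplus_j(2\pi i\mathbb Z+\xi_j\mathbb Z).\tag{2.1}$$
Note that $\Lambda$ is a cocompact lattice in $\mathbb C^n$.

Call $\rho$ *adapted* to $\mathcal P$ if all the $M_j$ are loxodromic and all the $\rho_v$ are irreducible. Gallo, Kapovich and Marden [GKM, Part A] proved that a non-elementary $\rho$ admits a pants decomposition in which each pants group maps isomorphically onto a rank two Schottky group. In particular, **every non-elementary representation is adapted to some $\mathcal P$.**

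**Lemma 2.1.** *Let $\rho_u$ be adapted data and $\nabla_u$ flat connections, both depending continuously (respectively holomorphically) on a point $u$ of a ball. Suppose they have the same traces on all cuffs. Then in suitable frames $\nabla_u$ has the data of $\rho_u^{\tau(u)}$, where $\tau$ is continuous (respectively holomorphic).*

*Proof.* By the Fricke–Vogt theorem, an irreducible representation of a pants group is determined up to conjugacy by its three boundary traces. The conjugating matrix spans the one-dimensional solution space of a linear system, and is unique in $G$ up to sign. On a ball it can therefore be chosen continuously (respectively holomorphically). In the resulting frames, the transport along $\delta_j$ differs from $D_j$ by an element of the centralizer of $M_j$. Take a logarithm. ∎

## 3. WKB estimates on Jenkins–Strebel surfaces

### 3.1. Periodic differentials

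Call $q\in\mathrm{QD}(X)$ *$\mathcal P$-periodic* if its zeros are simple and the complement of its singular horizontal trajectories consists of $n$ cylinders with cores $c_1,\dots,c_n$. Let $\ell_j$ and $h_j$ be their circumferences and heights. We take $c_j$ to be the middle trajectory of its cylinder. The singular trajectories in $P_v$ then form a trivalent spine $\Theta_v$ of $P_v$, which is a theta graph or a dumbbell.

**Lemma 3.1.** *Given $X$ and $\mathcal P$, the differentials that are $\phi\mathcal P$-periodic for some $\phi\in\mathrm{Mod}$ are dense in $\mathrm{QD}(X)$.*

*Proof.* Taking the horizontal foliation is a homeomorphism from $\mathrm{QD}(X)$ to the space of measured foliations [HM]. The group $\mathrm{Mod}$ acts minimally on projective measured foliations [FLP], so the positive multiples of the multicurves $\phi(c_1+\dots+c_n)$ are dense. Having simple zeros is an open and dense condition. ∎

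Fix a $\mathcal P$-periodic $q$. Let $\hat X\to X$ be the double cover on which $\varpi=\sqrt{-q}$ is defined, and let $\iota$ be its involution. It has genus $4g-3$, so the anti-invariant part $H_1^-$ of $H_1(\hat X,\mathbb R)$ has dimension $2n$. For $\psi\in\mathrm{QD}(X)$, the form $-\psi/(2\varpi)$ is holomorphic and anti-invariant.

Orient $c_j$, and let $\hat c_j$ be its lift with $\oint_{\hat c_j}\varpi=i\ell_j$. A *transversal* is a smooth oriented closed curve $\gamma$ that avoids the zeros of $q$ and is transverse to the horizontal foliation. It has a closed lift $\hat\gamma$ along which $\operatorname{Re}\varpi>0$. If it meets $c_j$ in $m_j$ points, then $\operatorname{Re}\oint_{\hat\gamma}\varpi=\sum m_jh_j$.

**Lemma 3.2.**

(a) *There are transversals $\gamma_1,\dots,\gamma_n$ such that the matrix $m_{kj}=\#(\gamma_k\cap c_j)$ is invertible.*

(b) *For each $w\in\mathbb C^n$ there is a unique $\psi_w\in\mathrm{QD}(X)$ such that $\omega_w:=-\psi_w/(2\varpi)$ has periods $\oint_{\hat c_j}\omega_w=w_j$.*

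(c) *The linear map $\mathbb R^n\to\mathbb R^n$, $x\mapsto\big(\operatorname{Im}\oint_{\hat\gamma_k}\omega_x\big)_k$, is invertible.*

*Proof.* If the edges of $\Theta_v$ have lengths $e_1,e_2,e_3$, then the boundary lengths of $P_v$ are $(e_1+e_2,\,e_2+e_3,\,e_3+e_1)$ or $(e_1,\,e_2,\,e_1+e_2+2e_3)$. Hence any $m\in(2\mathbb Z)^n$ whose direction is close to that of $(\ell_j)$ determines positive integer weights on all edges, with total weight $m_j$ along each boundary circle of the $j$-th cylinder.

Mark that many interior points on each edge. In each cylinder, join the bottom points to the top points by disjoint transverse arcs that are vertical near their ends. This gives a union of transversals meeting $c_j$ in $m_j$ points. Such vectors $m$ span $\mathbb R^n$, so the intersection vectors of the components also span. This proves (a).

The cycles $\hat c_j-\iota\hat c_j$ are disjoint, and $\operatorname{Im}\varpi>0$ along them. So $\hat\gamma_k$ always crosses them with the same sign, and
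$$(\hat\gamma_k-\iota\hat\gamma_k)\cdot(\hat c_j-\iota\hat c_j)=2m_{kj}.$$
These $2n$ cycles therefore form a basis of $H_1^-$, in which the $\hat c_j-\iota\hat c_j$ span a Lagrangian subspace. By Riemann's bilinear relations, an anti-invariant holomorphic form vanishing on this subspace is zero. Since $\dim\mathrm{QD}(X)=n$, this gives (b). A holomorphic form whose periods are all real is zero, which gives (c). ∎

### 3.2. The differential equation

Below, $N\to\infty$ through a sequence of positive reals.

**Lemma 3.3.** *Let $a_N\to a$ and $b_N\to b$ in $C^\infty([0,1],\mathfrak{sl}_2)$. Let $T_N$ be the transport from $0$ to $1$ of $y'=-(Na_N+b_N)y$.*

(a) *If the eigenvalues of $a(s)$ are purely imaginary, possibly zero, for all $s$, then $\|T_N\|=e^{o(N)}$.*

(b) *Suppose $-a=C\operatorname{diag}(\mu,-\mu)C^{-1}$, with $C:[0,1]\to G$ smooth and $\mu$ nowhere zero. Let $\mu_N\to\mu$ be the corresponding eigenvalue of $-a_N$, and suppose $N\operatorname{Re}\mu_N$ is uniformly bounded below. Put*
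$$Z_N=N\int_0^1\mu_N,\qquad \kappa=-\int_0^1(C^{-1}bC+C^{-1}C')_{11}.$$
*Then*
$$T_N=e^{Z_N}\,C(1)\big[\operatorname{diag}(e^{\kappa},e^{-\kappa-2Z_N})+o(1)\big]C(0)^{-1}.$$

*Proof.* (a) Fix $\varepsilon>0$. Each $a(s_0)$ is conjugate to a triangular matrix with arbitrarily small off-diagonal entry. So there is a Hermitian norm for which $|\operatorname{Re}\langle a(s_0)y,y\rangle|\le\frac\varepsilon2|y|^2$. The same bound with $\varepsilon$ in place of $\varepsilon/2$ holds for $a_N(s)+b_N(s)/N$ when $s$ is near $s_0$ and $N$ is large. Covering $[0,1]$ by finitely many such intervals gives $1\le\|T_N\|\le C_\varepsilon e^{\varepsilon N}$.

(b) Choose frames $C_N\to C$ diagonalizing $a_N$, and put $\sigma=\operatorname{diag}(1,-1)$. In these frames the equation is $y'=(N\mu_N\sigma+R_N)y$, where $R_N\to-(C^{-1}bC+C^{-1}C')$.

Let $S_N$ be the off-diagonal matrix for which $\mu_N[\sigma,S_N]+R_N$ is diagonal. It is bounded in $C^1$. The substitution $y=(I+S_N/N)z$ gives
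$$z'=\big(N\mu_N\sigma+R_N^{\rm diag}+O(1/N)\big)z.$$
Divide $z$ by $\exp(N\int_0^s\mu_N)$. The diagonal part of the resulting equation has uniformly bounded forward propagators, because $N\operatorname{Re}\mu_N$ is bounded below. By Duhamel's formula and Gronwall's inequality, the $O(1/N)$ term changes its transport by $O(1/N)$. The formula follows. ∎

A *WKB sequence over $(X,q)$* is a sequence of flat connections
$$\nabla_N=d+N\Phi_N+B_N$$
on the smooth trivial bundle, with the following properties. The forms $\Phi_N$ have type $(1,0)$, we have $\Phi_N\to\Phi$ and $B_N\to B$ smoothly, and
$$N(\det\Phi_N-q)\to\psi_w+\eta$$
uniformly, for some $w\in\mathbb C^n$ and some smooth section $\eta$ of $K_X^2$.

Away from the zeros of $q$ we then have $N\sqrt{-\det\Phi_N}=N\varpi+\omega_w-\eta/(2\varpi)+o(1)$. Apply Lemma 3.3(b) along $c_j$ and along a transversal $\gamma$, with $C(1)=C(0)$. This gives
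$$\operatorname{tr}_{c_j}\nabla_N=2\cosh(iN\ell_j+\kappa_j+w_j)+o(1),\tag{3.1}$$
$$\operatorname{tr}_{\gamma}\nabla_N=\exp\Big(N\oint_{\hat\gamma}\varpi+\kappa_\gamma+\oint_{\hat\gamma}\omega_w\Big)(1+o(1)).\tag{3.2}$$
The constants $\kappa_j$ and $\kappa_\gamma$ depend on $\Phi$, $B$ and $\eta$, but not on $w$.

**Lemma 3.4.** *Let $\nabla_N$ be a WKB sequence. Suppose that in some frames it has the data of $\rho_N^{\tau_N}$, where the data $\rho_N$ converge to adapted data $\rho$. Then $|\operatorname{Re}\tau_{N,j}|/N\to h_j$.*

*Proof.* Moving the base points and transporting the frames does not change the data. So we may assume $p_v\in\Theta_v$. Let $g_{N,v}\in G$ be the frames. The edges of $\Theta_v$ are smooth up to their end points, and $\Phi$ has imaginary eigenvalues along them. By Lemma 3.3(a), the transport along any fixed path in $\Theta_v$ has norm $e^{o(N)}$.

In particular, $\|g_{N,v}\,\rho_{N,v}(\gamma)\,g_{N,v}^{-1}\|=e^{o(N)}$ for each $\gamma\in\pi_1P_v$. By Burnside's theorem, four of the matrices $\rho_v(\gamma)$ form a basis of $M_2(\mathbb C)$. Hence conjugation by $g_{N,v}$ has norm $e^{o(N)}$ on $M_2(\mathbb C)$, and so $\|g_{N,v}^{\pm1}\|=e^{o(N)}$.

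The arc $\delta_j$ is homotopic to a path in a spine, followed by a vertical segment across the $j$-th cylinder that avoids the zeros, followed by a path in a spine. By Lemma 3.3(b), the transport along the segment has norm $e^{Nh_j+o(N)}$. Therefore
$$\|D_{N,j}\exp(\tau_{N,j}H_{N,j})\|=e^{Nh_j+o(N)}.$$
The left side is within bounded factors of $e^{|\operatorname{Re}\tau_{N,j}|}$. ∎

## 4. Non-elementary representations

We prove that case 1 of Theorem A is realized, together with the density statement.

Let $\rho$ be non-elementary. Let $X_0$ be non-hyperelliptic, or arbitrary if $g=2$. Such surfaces are dense in Teichmüller space. It suffices to find regular systems with monodromy in $\mathrm{Mod}\cdot\rho$ on surfaces arbitrarily close to $X_0$, since we can then change the marking.

**Step 1: a family of systems.** The surface $X_0$ carries a regular system. For $g=2$, take one whose entries span the holomorphic 1-forms. For $g\ge3$ this is the Noether–Gieseker theorem; see [MT, Theorem 4 and the remark following it].

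The derivative of $\det$ at $A$ is $B\mapsto-\operatorname{tr}(AB)$. So $(X,A)\mapsto(X,\det A)$ is a submersion at regular systems, and in particular it is open there. By [GKM] and Lemma 3.1, after replacing $\rho$ by an element of its orbit, there are a pants decomposition $\mathcal P$ and a regular system $(X_0,A_0)$ such that $\rho$ is adapted to $\mathcal P$ and $q_0=\det A_0$ is $\mathcal P$-periodic. Choose a local holomorphic section $(X,q)\mapsto\mathbf A(X,q)$ of $\det$ through $A_0$, consisting of regular systems.

For small $\zeta\in\mathbb C^n$, cut the $j$-th cylinder of $q_0$ and reglue it by the complex translation $\zeta_j$. This gives a holomorphic family $(X_\zeta,q_\zeta)$ of $\mathcal P$-periodic differentials, with circumferences $\ell_j$ and heights $h_j+\operatorname{Im}\zeta_j$. Let $\psi_{\zeta,w}\in\mathrm{QD}(X_\zeta)$ be given by Lemma 3.2(b). It is holomorphic in $(\zeta,w)$. For $w$ bounded and $N$ large, define the regular system
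$$A_N(\zeta,w)=N\,\mathbf A\big(X_\zeta,\ q_\zeta+\psi_{\zeta,w}/N\big).$$

**Step 2: prescribing the cuff traces.** Let $f_N(\zeta,w)\in\mathbb C^n$ be the vector of cuff traces of $A_N(\zeta,w)$. It is holomorphic. Let $N\to\infty$ along a sequence for which each $e^{iN\ell_j}$ has a limit $e^{i\varphi_j}$.

The derivation of (3.1) uses only the pull-back of the connection to the closed trajectory $c_j$. It therefore applies along any convergent sequence $(\zeta_N,w_N)$. It follows that $f_N$ converges locally uniformly to the map
$$f(\zeta,w)=\big(2\cosh(i\varphi_j+\kappa_j(\zeta)+w_j)\big)_j ,$$
which is consequently holomorphic.

Choose $w^0$ with $f(0,w^0)=(\operatorname{tr}\rho(c_j))_j$. These traces differ from $\pm2$, so $(\zeta,w)\mapsto(\zeta,f(\zeta,w))$ is a local biholomorphism at $(0,w^0)$. For large $N$, the maps $(\zeta,w)\mapsto(\zeta,f_N(\zeta,w))$ then have inverses on a fixed neighbourhood of the image point. We obtain an arbitrarily small ball $U\ni0$, independent of $N$, and a convergent sequence of holomorphic maps $w_N:U\to\mathbb C^n$ with
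$$f_N(\zeta,w_N(\zeta))=(\operatorname{tr}\rho(c_j))_j .$$
By Lemma 2.1, the monodromy of $A_N(\zeta,w_N(\zeta))$ is $\rho^{\tau_N(\zeta)}$ for a holomorphic map $\tau_N:U\to\mathbb C^n$.

**Step 3: the twists cover a large ball.** For each fixed $\zeta\in U$, Lemma 3.4 gives
$$|\operatorname{Re}\tau_{N,j}(\zeta)|/N\to h_j+\operatorname{Im}\zeta_j>0 .$$
By Baire's theorem, the functions $\operatorname{Re}\tau_N/N$ are uniformly bounded on some ball $U'\subset U$. Let $\zeta_*$ be its centre. By Montel's theorem, a subsequence of
$$\big(\tau_N-i\operatorname{Im}\tau_N(\zeta_*)\big)/N$$
converges locally uniformly on $U'$.

The $j$-th component of the limit has real part $\pm(h_j+\operatorname{Im}\zeta_j)$, so it equals $\mp i\zeta_j$ plus a constant. The limit is thus an invertible affine map. It follows that $\tau_N(U')$ contains a ball of radius $cN$, for some fixed $c>0$ and all large $N$ in the subsequence.

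For large $N$ this ball meets the lattice $\Lambda$. By (2.1), there is $\zeta\in U'$ such that $A_N(\zeta,w_N(\zeta))$ has monodromy in $\mathrm{Mod}\cdot\rho$. ∎

## 5. Elementary representations, and Corollary B

### 5.1. Necessity in Theorem A

Let $\rho$ be the monodromy of $(X,A)$. There is a holomorphic map $F:\tilde X\to G$ with $dF+AF=0$ and $F(\gamma x)=F(x)\rho(\gamma)^{-1}$.

If $\rho$ is unitary, then $\operatorname{tr}FF^*$ is a subharmonic function on $X$. It is constant, so $F$ is constant and $\rho$ is trivial.

A $\rho$-invariant line defines a degree zero line subbundle of $\mathcal O^2$. Such a subbundle is constant, because it corresponds to a map $X\to\mathbb{CP}^1$ of degree zero. If $\rho$ preserves a pair of lines, apply this on a cover of degree at most two. It shows that $A$ is diagonal in a constant basis.

So if $\rho$ is elementary, we may assume
$$A=\begin{pmatrix}\alpha&\beta\\0&-\alpha\end{pmatrix}.$$
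If there is no loxodromic element, then $\operatorname{Re}\alpha$ has no periods, so $\alpha=0$. The monodromies of such systems are exactly those of case 3, by Haupt's theorem. It remains to realize case 2.

### 5.2. A pants decomposition for reducible representations

Let $\rho$ be upper triangular with diagonal $(\chi,\chi^{-1})$, where $\chi$ is not unitary. It acts on $\mathbb C$ by affine maps with linear part $\chi^2$. Call $\rho$, or its restriction to a subgroup, *split* if it has a fixed point in $\mathbb C$.

Since $H^1(\Sigma,\mathbb C_{\chi^2})$ has dimension $2g-2>0$, there is a non-split representation with diagonal $(\chi,\chi^{-1})$. If an upper triangular system realizes it, then the diagonal part of that system realizes the split one. So we assume that $\rho$ is non-split.

**Lemma 5.1.** *There is a pants decomposition with $|\chi(c_j)|\ne1$ for all $j$ and with every $\rho_v$ non-split.*

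*Proof.* Start with a decomposition by non-separating curves. Let $S$ be the set of nonzero classes among the $[c_j]$ and $[c_j]\pm[c_k]$. Choose a simple closed curve $e$ with $|\chi(e)|\neq1$ and $e\cdot s\ne0$ for all $s\in S$. This is possible because every primitive homology class contains a simple curve. After applying a high power of the Dehn twist about $e$ to the decomposition, $\log|\chi|$ vanishes nowhere on $S$. (Compare [GKW, §3].)

Some pair of pants is non-split. Otherwise, adjacent lifted pants in the universal cover would have the same fixed point, since they share a loxodromic element, and $\rho$ would be split.

Suppose a non-split $P$ is adjacent to a split $P'$ along the cuff $c$. The four-holed sphere $P\cup_cP'$ has standard boundary generators with $x_1x_2x_3x_4=1$, where $\pi_1P=\langle x_1,x_2\rangle$ and $\pi_1P'=\langle x_3,x_4\rangle$. Let $z_i\in\mathbb C$ be the fixed point of $x_i$. Then $z_1\ne z_2$, and we may assume $z_3=z_4=0$. Since $x_1x_2$ fixes $0$, we have $z_2\neq0$.

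Thus the simple curve $y=x_2x_3$ does not fix $0$. Its homology class is zero or lies in $\pm S$, so it acts as a nontrivial translation or as a loxodromic map. In either case its periodic points in $\mathbb C$ are fixed points.

Replace $c$ by its image under the $k$-th power of the Dehn twist about $y$. The two pants groups become
$$\langle x_1,\ y^kx_2y^{-k}\rangle\quad\text{and}\quad\langle y^kx_3y^{-k},\ x_4\rangle .$$
For large $k$ we have $y^kz_2\ne z_1$ and $y^k0\neq0$, so both are non-split. The other pants and the homology classes of all cuffs are unchanged. Repeat until no split pants remain. ∎

### 5.3. Realization by plumbing

Take the decomposition of Lemma 5.1 and upper triangular data $(\rho_v,D_j)$. Write $\chi=\exp(-2\pi i\theta)$ with $\theta\in H^1(\Sigma,\mathbb C)$. The values of $\theta$ on the cuffs are not real.

The boundary classes of $P_v$ are three primitive classes with sum zero, so they span a plane. We can therefore choose $\theta'\in H^1(\Sigma,\mathbb C)$ whose restriction to each of these planes is not proportional to that of $\theta$.

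Identify the interior of $P_v$ with a thrice-punctured Riemann sphere. Let $\alpha_v$ and $\beta_v$ be the 1-forms on it with at most simple poles at the punctures, whose residues are the values of $\theta$ and $\theta'$ on the loops around the punctures.

*The triangular system with entries $\alpha_v,\beta_v$ has non-split monodromy.* A fixed point would give a single-valued solution of $du=-2\alpha_vu-\beta_v$. The residues of $2\alpha_v$ are not integers. Comparing Laurent coefficients in a coordinate in which $\alpha_v$ is a multiple of $dz/z$ shows that $u$ is holomorphic at each puncture. So $u$ is constant and $\beta_v=-2u\alpha_v$, contrary to the choice of $\theta'$.

At the two punctures corresponding to $c_j$, choose coordinates $z_j,z_j'$ in which the forms $\alpha_v$ are $\theta_j\,dz_j/z_j$ and $-\theta_j\,dz'_j/z'_j$. Scale them so that the closed unit coordinate discs are defined and disjoint.

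Let $X_t$ be obtained by the plumbing $z_jz_j'=t_j$. The $\alpha_v$ glue to a holomorphic 1-form $\alpha_t$. The $\beta_v$ define a section of the dualizing sheaf of the nodal curve at $t=0$. The spaces of such sections form a rank $g$ vector bundle over the parameter polydisc, so this section extends to a holomorphic family $\beta_t$. Put
$$A_t=\begin{pmatrix}\alpha_t&\beta_t\\0&-\alpha_t\end{pmatrix}.$$

Now regard $P_v$ as the complement of the unit discs in its sphere. The monodromy of $A_t$ on $P_v$ is holomorphic near $t=0$, is non-split, and has the same diagonal as $\rho_v$. Such a representation is determined by the two distinct fixed points in $\mathbb C$ of two boundary generators. So there are upper triangular frames, holomorphic near $t=0$, in which this monodromy equals $\rho_v$.

Write $t_j=e^{s_j}$. The choice of logarithms marks $X_t$, with $\delta_j$ crossing the neck along $z_j=e^{rs_j}$, $0\le r\le1$. In our frames, the transport along $\delta_j$ is $D_j$ times an element of the centralizer of $M_j$. It therefore equals $D_j$ as soon as their upper left entries agree.

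The ratio of these entries is $\exp(-\theta_js_j+F_j(t))$, with $F_j$ holomorphic near $t=0$. It remains to solve
$$s_j=\frac{2\pi ik_j+F_j(e^{s_1},\dots,e^{s_n})}{\theta_j}\qquad(1\le j\le n)$$
for some integers $k_j$.

Let $R$ bound the $|F_j/\theta_j|$ near $0$. Since $\theta_j\notin\mathbb R$, we can choose $k_j$ so that $\operatorname{Re}(2\pi ik_j/\theta_j)$ is as negative as we like. The right side then maps the polydisc $\{|s_j-2\pi ik_j/\theta_j|\le R\}$ into itself, and Brouwer's theorem gives a solution. This completes the proof of Theorem A. ∎

### 5.4. Proof of Corollary B

If $\rho$ takes values in $\Gamma$, the map $F$ of §5.1 descends to a holomorphic map $f:X\to G/\Gamma$ inducing $\rho$. Since $G$ is 2-connected, the homotopy class of a map $\Sigma\to G/\Gamma$ is determined by the induced representation.

In a torsion-free cocompact lattice, every nontrivial elementary subgroup is cyclic with a loxodromic generator. So every representation into such a lattice is covered by Theorem A. This proves (1).

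For (2), map $\pi_1\Sigma$ onto a free group of rank two, and map that onto a non-elementary subgroup of $\Gamma$. Theorem A gives regular systems with this monodromy on a dense set of surfaces. A regular $A$ vanishes nowhere, since $\mathrm{QD}(X)$ has no base points. So $f$ is an immersion.

If $f$ is not generically injective, then $X$ is a nontrivial unramified cover of the normalization of $f(X)$. Such $X$ lie in finitely many proper subvarieties of $\mathcal M_g$, and removing them leaves a dense set. ∎

## 6. Connections on a fixed bundle

Fix $X$, with canonical bundle $K$, and a bundle $E$. Let $\operatorname{Conn}(E)$ be the set of holomorphic connections on $E$. If it is nonempty, it is an affine space of dimension $h^0(\operatorname{ad}E\otimes K)=n+h^0(\operatorname{ad}E)$.

**Lemma 6.1.** *Conditions (3) and (4) of Theorem C are equivalent.* (For $g=2$, compare [HL].)

*Proof.* By Weil's criterion, $\operatorname{Conn}(E)$ is empty exactly when $E\cong L\oplus L^{-1}$ with $\deg L\ne0$. Assume it is nonempty.

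A reducible connection preserves a line subbundle $L$ of degree zero. The traceless endomorphisms preserving $L$ form a bundle isomorphic to $E\otimes L$. So the connections preserving $L$, if there are any, form an affine space of dimension
$$h^0(E\otimes L\otimes K)=2g-2+\dim\operatorname{Hom}(L,E).$$

If $E\cong L\oplus L$, there is a one-parameter family of such subbundles. The reducible connections then have dimension at most $2g+1<3g=\dim\operatorname{Conn}(E)$.

Otherwise there are at most two such subbundles, and each contributes dimension at most $2g-1$. This is less than $\dim\operatorname{Conn}(E)$ unless $g=2$ and $h^0(\operatorname{ad}E)=0$. Given that $L$ exists, the latter means that the extension is non-split and $L^2\not\cong\mathcal O$.

In this remaining case, give $L$ its unitary flat structure. By Hodge theory, the extension class lifts to flat cohomology, so some connection preserves $L$. Both dimensions equal $3$, so every connection does. ∎

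### 6.1. The Hodge moduli space

For $\lambda\in\mathbb C$, a *$\lambda$-connection* on a bundle is a holomorphic operator $D$ with $D(fs)=\lambda\,s\,df+fDs$, compatible with the trivialized determinant. For $\lambda=0$ it is a traceless Higgs field.

We use Simpson's quasi-projective moduli space $\lambda:\mathsf M\to\mathbb C$ of semistable $\lambda$-connections, constructed as a GIT quotient in [S1] and [S2]. Write $\mathsf M_0$ and $\mathsf M_1$ for its fibres over $0$ and $1$. We need the following standard facts.

* **(M1)** Stable points correspond to isomorphism classes of stable objects, and a universal family exists locally near them. For $\lambda\neq0$ every object is semistable, and stable means irreducible. A Higgs field whose determinant has simple zeros is stable.
* **(M2)** Scaling $D$ gives a $\mathbb C^*$-action, and $\mathsf M\setminus\mathsf M_0\cong\mathsf M_1\times\mathbb C^*$. Every orbit has a limit as the scalar tends to $0$. The Hitchin map $\det:\mathsf M_0\to\mathrm{QD}(X)$ is proper.
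* **(M3)** Suppose an algebraic family of irreducible connections over a punctured curve has a limit in $\mathsf M_1$. Then, after a finite base change, it extends across the puncture as a family of bundles with connection. This is the usual lifting property of GIT quotients.
* **(M4)** There is a very ample line bundle $\mathcal L$ on $\mathsf M_1$ whose pull-back to the base of any family $\mathcal E$ is, functorially, a fixed power of the determinant of cohomology $\det R\Gamma(\mathcal E)$.

For (M4), the GIT polarization in [S1, I, §4] is built from the lines $\det H^0(E(kp))$, with $p\in X$ and $k\gg0$. Since $\det E$ is trivialized, each of these equals $\det R\Gamma(E)$ up to a constant line.

**Lemma 6.2.** *Let $C$ be a smooth projective curve and $o\in C$. Let $\mathcal F$ be a bundle on $X\times C$, identified over $C\setminus o$ with the constant family $E$. Suppose that near $X\times\{o\}$ it has a holomorphic connection $\nabla$ along the $X$-direction. Then the constant trivialization of $\det R\Gamma(\mathcal F)$ over $C\setminus o$ extends to a trivialization over $C$.*

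*Proof.* The order of this trivialization at $o$ is $\deg\det R\Gamma(\mathcal F)$. By Grothendieck–Riemann–Roch, this equals $-c_2(\mathcal F)$. We show that $c_2(\mathcal F)=0$.

Choose a coordinate $t$ at $o$ so that $\nabla$ is defined for $|t|<4$. Choose $\nabla^0\in\operatorname{Conn}(E)$, and a smooth function $\phi$ on $C$ that equals $1$ on $|t|\le2$ and is supported in $|t|<3$. Define a smooth connection on $\mathcal F$ as follows.

* Its $(0,1)$-part is $\bar\partial_{\mathcal F}$.
* Its $(1,0)$-part along $X$ is $\phi\nabla+(1-\phi)\nabla^0$.
* Its $(1,0)$-part along $C$ is the product connection outside $|t|<1$, extended smoothly inside.

Let $R$ be its curvature and let $x$ be a local coordinate on $X$. Since $R^{0,2}=0$, the form $\operatorname{tr}(R\wedge R)$ is a multiple of
$$\operatorname{tr}(R_{x\bar x}R_{t\bar t}-R_{x\bar t}R_{t\bar x}).$$
We have $R_{x\bar x}=0$ everywhere, because the connection is holomorphic on each copy of $X$. We also have $R_{x\bar t}=0$ on $|t|<2$, and $R_{t\bar x}=0$ outside $|t|\le1$. So the Chern–Weil form vanishes identically. ∎

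### 6.2. Degeneration to Higgs fields

**Proposition 6.3.** *Suppose $E$ has an irreducible holomorphic connection. Then there are a nonempty open set $W\subset\mathrm{QD}(X)$, an integer $r\ge1$, and $\mathfrak{sl}_2$-valued forms $\Phi(\epsilon,q)$ of type $(1,0)$ and $B(\epsilon,q)$ of type $(0,1)$ with the following properties. They are defined for small $\epsilon\in\mathbb C$ and $q\in W$, are smooth in all variables, and are holomorphic in $(\epsilon,q)$. Moreover:*

(a) *for $\epsilon\ne0$, the connection $d+\epsilon^{-r}\Phi+B$ is flat, and its underlying holomorphic bundle is isomorphic to $E$;*

(b) *$\det\Phi(\epsilon,q)=q+\epsilon^r\eta(\epsilon,q)$, with $\eta$ smooth.*

*Proof.* **Step 1: the variety $Y$.** On irreducible connections, the fibres of $\operatorname{Conn}(E)\to\mathsf M_1$ are the orbits of $\operatorname{Aut}E$. They have dimension $h^0(\operatorname{ad}E)$. Take an $n$-dimensional affine subspace $V\subset\operatorname{Conn}(E)$ that is transverse to one such orbit at a point. Then $V\to\mathsf M_1$ is generically finite onto its image.

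Let $Z$ be the normalization of the closure of this image in the function field $\mathbb C(V)$. Let $Y$ be the normalization, in $\mathbb C(V\times\mathbb C^*)$, of the closure of the image of $V\times\mathbb C^*$ in $\mathsf M$. Then $Y$ is normal and irreducible of dimension $n+1$. It is finite over $\mathsf M$, and it inherits the $\mathbb C^*$-action.

Let $Y_0\subset Y$ be the subscheme $\lambda=0$. By (M2), it is nonempty and $Y\setminus Y_0=Z\times\mathbb C^*$.

**Step 2: $Z$ has $n$ algebraically independent regular functions.** The underlying bundle of the family over $V$ is constant. By (M4), the pull-back of $\mathcal L$ to $V$ therefore has a constant trivialization. Each section $s$ of $\mathcal L$ thus gives a polynomial $f_s$ on $V$, which we view as a rational function on $Z$.

We claim that $f_s$ is regular on $Z$. If not, then by normality it has a polar divisor. We can then find a smooth pointed curve $(C,o)$ mapping to $Z$ along which $f_s$ has a pole at $o$, and such that $C\setminus o$ lifts to the irreducible locus of $V$.

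By (M3), after a finite base change the family of connections extends across $o$. The section $s$ is regular at $o$. Complete $C$, extending the bundle by the constant family at the added points. By Lemma 6.2, the constant trivialization of $\mathcal L$ extends to a trivialization at $o$. So $f_s$ is regular at $o$, a contradiction.

Since $\mathcal L$ is very ample, the ratios $f_s/f_{s'}$ generate a field of transcendence degree $n$. Hence $n$ of these functions, say $f_1,\dots,f_n$, are algebraically independent.

**Step 3: $\det:Y_0\to\mathrm{QD}(X)$ is onto.** This map is proper and equivariant. Let $b$ be the dimension of its image. By properness, $H^0(Y_0,\mathcal O)$ is a finitely generated graded module over the polynomial ring $\mathbb C[\mathrm{QD}(X)]$, whose generators have weight $2$. Its support has dimension $b$. Therefore
$$\sum_{j\le k}\dim H^0(Y_0,\mathcal O)_j=O(k^b).$$

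Let $R_k$ be the space of regular functions of weight $k$ on $Y$. The filtration
$$R_k\supset\lambda R_{k-1}\supset\lambda^2R_{k-2}\supset\cdots$$
has zero intersection, because $Y$ is integral and $Y_0\ne\emptyset$. Its successive quotients embed in the spaces $H^0(Y_0,\mathcal O)_j$ for $j\le k$. So $\dim R_k=O(k^b)$.

On the other hand, there is $l\ge1$ with $\lambda^lf_i\in R_l$ for all $i$. The monomials of degree at most $k$ in the $f_i$, multiplied by $\lambda^{lk}$, give $\binom{k+n}{n}$ linearly independent elements of $R_{lk}$. Hence $b=n$.

**Step 4: local coordinates.** Choose a component of $Y_0$ that maps onto $\mathrm{QD}(X)$. It has dimension $n$. Since $Y$ is normal, near a general point of this component there are holomorphic coordinates $(\epsilon,z)$ on $Y$ with $\lambda=\epsilon^r$. At a general point we also have the following.

* The map $z\mapsto\det(0,z)$ is a local biholomorphism, and its values have simple zeros.
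* Every nearby point with $\epsilon\ne0$ represents a multiple of an irreducible connection on $E$.

For the second property, the exceptional points of $Y\setminus Y_0$ lie in a proper closed subvariety of $Y\setminus Y_0$. Its closure meets $Y_0$ in dimension less than $n$.

By (M1), there is a holomorphic family of $\epsilon^r$-connections over this coordinate neighbourhood. Extend a smooth unimodular frame of the central bundle to the family, using local holomorphic trivializations and a partition of unity on $X$, and normalize its determinant. The resulting frame is holomorphic in $(\epsilon,z)$.

In this frame the holomorphic structure is $\bar\partial+B$ and the $\epsilon^r$-connection is $\epsilon^r\partial+\Phi$. This gives (a), and also
$$\bar\partial\Phi+[B,\Phi]+\epsilon^r\partial B=0 .$$
Thus $\bar\partial\det\Phi$ is divisible by $\epsilon^r$. So the Taylor polynomial $Q(\epsilon,z)$ of $\det\Phi$ in $\epsilon$, taken to degree $r-1$, has values in $\mathrm{QD}(X)$. Taking $(\epsilon,Q)$ as new coordinates gives (b). ∎

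## 7. Proof of Theorem C

The implications (2)⇒(1)⇒(3) are clear, and (3)⇔(4) is Lemma 6.1. We prove (3)⇒(2).

**Step 1: the connections.** Take the family of Proposition 6.3. By Lemma 3.1, choose $q\in W$ that is $\mathcal P$-periodic for some $\mathcal P$. For $w$ bounded and $N$ large, put
$$\nabla_N(w)=d+N\,\Phi\big(N^{-1/r},\,q+\psi_w/N\big)+B\big(N^{-1/r},\,q+\psi_w/N\big).$$
Each of these is isomorphic to a holomorphic connection on $E$.

Whenever $w_N\to w$, the connections $\nabla_N(w_N)$ form a WKB sequence. Its limits $\Phi(0,q)$, $B(0,q)$ and $\eta(0,q)$ do not depend on $w$. So (3.1) and (3.2) hold locally uniformly in $w$, with fixed constants $\kappa_j$ and $\kappa_\gamma$.

Take the transversals $\gamma_k$ of Lemma 3.2, and define a linear map $J:\mathbb R^n\to\mathbb R^n$ by
$$\sum_jm_{kj}(Jx)_j=\operatorname{Im}\oint_{\hat\gamma_k}\omega_x .$$
It is invertible by Lemma 3.2. Fix a closed ball $\mathbb B\subset\mathbb R^n_{>0}$ so large that $J\mathbb B$ contains a closed ball of radius $\pi\sqrt n+1$.

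**Step 2: real cuff lengths.** Fenchel–Nielsen coordinates give a continuous family of Fuchsian representations $\rho_x$, for $x\in\mathbb B$, with real data and
$$\operatorname{tr}\rho_x(c_j)=2\varepsilon_j\cosh x_j ,$$
where the signs $\varepsilon_j$ are constant. These data are adapted to $\mathcal P$. For real $\tau$, the representation $\rho_x^\tau$ is a Fenchel–Nielsen twist of $\rho_x$, so it is Fuchsian.

Let $N\to\infty$ along a sequence for which all the $e^{iN\ell_j}$ converge. By (3.1), the cuff traces of $\nabla_N(w)$ converge locally uniformly to $\big(2\varepsilon_j\cosh(w_j-w^0_j)\big)_j$ for some $w^0\in\mathbb C^n$. This limit is biholomorphic on a neighbourhood of $w^0+\mathbb B$. So for large $N$ there are continuous maps $w_N:\mathbb B\to\mathbb C^n$, with $w_N(x)\to w^0+x$ uniformly, such that $\nabla_N(w_N(x))$ has the same cuff traces as $\rho_x$.

By Lemma 2.1, its monodromy is $\rho_x^{\tau_N(x)}$ with $\tau_N$ continuous. Lemma 3.4, applied along convergent sequences in $\mathbb B$, shows that $|\operatorname{Re}\tau_{N,j}|/N\to h_j$ uniformly. For large $N$ the sign of $\operatorname{Re}\tau_{N,j}$ is therefore constant on $\mathbb B$. After passing to a subsequence and changing the signs of some $H_j$, we have
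$$\operatorname{Re}\tau_{N,j}(x)=Nh_j+o(N)\quad\text{uniformly on }\mathbb B.\tag{7.1}$$

**Step 3: the imaginary parts of the twists.** Fix $k$, and put $m=(m_{kj})_j$. The curve $\gamma_k$ is homotopic to a product of loops in the pants and of $m_j$ arcs $\delta_j^{\pm1}$ for each $j$. Hence
$$\operatorname{tr}\rho_x^\tau(\gamma_k)=\sum_{\nu\in\mathbb Z^n,\ |\nu_j|\le m_j}C_\nu(x)\,e^{\nu\cdot\tau},$$
where the coefficients $C_\nu$ are continuous and **real**.

Set $\tau=\tau_N(x)$. By (3.2), the modulus of the sum is comparable to $e^{Nm\cdot h}$. By (7.1), every term with $\nu\ne m$ is exponentially smaller. So, uniformly on $\mathbb B$,
$$C_m(x)\,e^{m\cdot\tau_N(x)}=\exp\Big(N\oint_{\hat\gamma_k}\varpi+\kappa_{\gamma_k}+\oint_{\hat\gamma_k}\omega_{w^0+x}\Big)(1+o(1)).$$

Take arguments modulo $\pi$. Since $\tau_N$ is continuous and $\mathbb B$ is connected, there are real constants $b_{N,k}$ such that
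$$\sum_jm_{kj}\operatorname{Im}\tau_{N,j}(x)=\operatorname{Im}\oint_{\hat\gamma_k}\omega_x+b_{N,k}+o(1).$$
This holds for every $k$. Inverting the matrix $(m_{kj})$ gives vectors $v_N\in\mathbb R^n$ with
$$\operatorname{Im}\tau_N(x)=Jx+v_N+o(1)\quad\text{uniformly on }\mathbb B .$$

**Step 4: conclusion.** By the choice of $\mathbb B$, the set $J\mathbb B+v_N$ contains a closed unit ball centred at a point of $2\pi\mathbb Z^n$. Once the error term is smaller than $1$, Brouwer's theorem gives $x_N\in\mathbb B$ with $\operatorname{Im}\tau_N(x_N)\in2\pi\mathbb Z^n$.

The monodromy of $\nabla_N(w_N(x_N))$ is then $\rho_{x_N}^{\operatorname{Re}\tau_N(x_N)}$, which is Fuchsian. Its trace on $\gamma_1$ tends to infinity in modulus as $N\to\infty$, so infinitely many conjugacy classes occur. ∎
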